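# The range of the complex Monge–Ampère operator for arbitrary weights, and a counterexample to the bounded subsolution conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guedj and Zeriahi characterized the Monge–Ampère measures of the classes $\mathcal E^p$ by an integrability condition. Darvas, Di Nezza and Lu extended this to doubling weights. We prove that the theorem holds for every weight, up to a dilation of the weight. We then show that on projective manifolds of dimension at least 3, an exact integrability criterion exists if and only if the weight is doubling. The same construction disproves Kołodziej's bounded subsolution conjecture: there are a continuous $\omega$-psh function $\psi$ and a smooth density $f>0$ such that $f\,\mathrm{MA}(\psi)$ has no bounded potential.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n$. Write $\mathrm{MA}(u)$ for the non-pluripolar product $(\omega+dd^cu)^n$ divided by $\int_X\omega^n$. Let $\mathcal E$ be the set of $\omega$-psh functions $u\le0$ for which $\mathrm{MA}(u)$ has mass 1.

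A *weight* is a continuous strictly increasing function $\chi:[0,\infty)\to[0,\infty)$ with $\chi(0)=0$ and $\chi(\infty)=\infty$. It is *doubling* if $\limsup_{t\to\infty}\chi(2t)/\chi(t)<\infty$. Put
$$\mathcal E_\chi=\Big\{u\in\mathcal E:\int\chi(-u)\,\mathrm{MA}(u)<\infty\Big\},\qquad \widetilde{\mathcal E}_\chi=\bigcup_{\varepsilon>0}\mathcal E_{\chi(\varepsilon\,\cdot)} .$$
Membership in $\widetilde{\mathcal E}_\chi$ does not depend on the additive normalization of $u$. For a probability measure $\mu$, consider two conditions.

- $(I_\chi)$: $\int\chi(-u)\,d\mu<\infty$ for every $u\in\mathcal E_\chi$.
- $(\widetilde I_\chi)$: for every $u\in\widetilde{\mathcal E}_\chi$ there is $\varepsilon>0$ with $\int\chi(-\varepsilon u)\,d\mu<\infty$.

If $\chi$ is doubling, then $\widetilde{\mathcal E}_\chi=\mathcal E_\chi$ and the two conditions coincide.

### Previous results

Guedj and Zeriahi [GZ, Theorem A] proved that $\mathrm{MA}(\mathcal E)$ is the set of non-pluripolar probability measures. Dinew [Di] proved that the potential is unique up to a constant.

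Theorem C of [GZ] states that, for $\chi(t)=t^p$,
$$\mu\in\mathrm{MA}(\mathcal E_\chi)\iff(I_\chi).\tag{1}$$
After work of Thai and Vu [TV], Darvas, Di Nezza and Lu [DDL, Theorem 1.4] proved (1) whenever $\chi(\lambda t)\le\lambda^M\chi(t)$ for all $\lambda\ge1$, $t\geq 0$. Their result also covers big classes with prescribed singularities. Up to replacing $\chi$ by a weight comparable at infinity, their hypothesis is the doubling condition. For faster weights there are sufficient conditions in terms of capacity [BGZ].

The endpoint of this scale is the class of bounded functions [GZ, Proposition 3.1]. In strictly pseudoconvex domains, a measure dominated by the Monge–Ampère measure of a bounded psh function has a bounded potential [Ko]. On compact Kähler manifolds the analogous statement holds for Hölder continuous potentials [DDG+]. Kołodziej's conjecture, in the formulation of [TV], is that $\mu\le C\,\mathrm{MA}(\psi)$ with $\psi$ bounded (respectively continuous) forces $\mu$ to have a bounded (respectively continuous) potential. The bounded case is Question 15 in [DGZ]. A necessary and sufficient condition for boundedness is announced in the preprint [Vu]; we neither use nor examine it here.

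### New results

**Theorem 1.** *For every weight $\chi$ and every probability measure $\mu$,*
$$(I_\chi)\ \Longrightarrow\ \mu\in\mathrm{MA}(\widetilde{\mathcal E}_\chi)\ \Longrightarrow\ (\widetilde I_\chi).$$
*For non-pluripolar $\mu$, the same holds in a big class, relative to a model potential of positive mass.*

No growth or convexity assumption is made. For doubling weights this is (1). The new part is the first implication; the second follows the argument of [GZ, Proposition 2.5].

In the next three statements, **$X$ is projective, $n\ge3$, and $\omega$ is any Kähler form with rational cohomology class.**

**Theorem 2.** *(a) There are a continuous $\omega$-psh function $\psi$ and a smooth function $f>0$ such that $f\,\mathrm{MA}(\psi)$ is a probability measure which is not the Monge–Ampère measure of any bounded $\omega$-psh function.*

*(b) On $\mathbb P^{n-1}\times\mathbb P^1$ there is a probability measure with a continuous potential in one Kähler class and no bounded potential in another.*

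So both versions of the conjecture are false.

**Theorem 3.** *Let $\chi$ be any weight that is not doubling. There are $\psi\in\bigcap_{\lambda>0}\mathcal E_{\chi(\lambda\,\cdot)}$ and a smooth function $f>0$ such that $f\,\mathrm{MA}(\psi)$ is a probability measure which does not belong to $\mathrm{MA}(\widetilde{\mathcal E}_\chi)$.*

Call a set of probability measures *solid* if, together with $\mu$, it contains every probability measure $\mu'\le C\mu$. Integrability conditions such as $(I_\chi)$ and $(\widetilde I_\chi)$ define solid sets. So does domination by a function of capacity, up to an unspecified constant factor. By Theorem 2, no such condition characterizes the measures with bounded potential.

**Corollary 4.** *For a weight $\chi$, the following are equivalent.*

1. *$\chi$ is doubling.*
2. *The equivalence (1) holds for all $\mu$.*
3. *One of the implications in Theorem 1 can be reversed for all $\mu$.*
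4. *$\mathrm{MA}(\mathcal E_\chi)$ or $\mathrm{MA}(\widetilde{\mathcal E}_\chi)$ is solid.*

*Proof.* By Theorem 1, item 1 implies items 2 and 3. Each of these implies item 4. By Theorem 3, item 4 implies item 1. ∎

We do not know whether Theorems 2 and 3 hold in dimension 2.

## 2. Proof of Theorem 1

We work in the general setting. Let $\theta$ be a smooth closed $(1,1)$-form in a big class. Let $\rho$ be a $\theta$-psh model potential of positive non-pluripolar mass. Normalize $\mathrm{MA}(u)=\theta_u^n/\int\theta_\rho^n$. Now $\mathcal E$ denotes the $\theta$-psh functions $u\le\rho$ for which $\mathrm{MA}(u)$ has mass 1, and $-u$ is replaced by $\rho-u$ in all definitions. The Kähler case is $\theta=\omega$, $\rho=0$.

We use the following standard facts. See [DDL] for (F1)–(F5) and [Ze] for (F6).

- **(F1)** We have $\rho\le0$, and $\mathrm{MA}(\rho)$ has bounded density. If $v$ is $\theta$-psh and $v-\rho$ is bounded, then $v-\sup_Xv\le\rho$.
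- **(F2)** If $u\in\mathcal E$ and $v$ is $\theta$-psh with $u\le v\le\rho$, then $v\in\mathcal E$.
- **(F3)** Non-pluripolar products are multilinear. For $u,v,w\in\mathcal E+\mathbb R$ and $0\le k\le n$,
$$\int_{\{u<v\}}\theta_v^k\wedge\theta_w^{n-k}\le\int_{\{u<v\}}\theta_u^k\wedge\theta_w^{n-k}.$$
- **(F4)** Every non-pluripolar probability measure is $\mathrm{MA}(\varphi)$ for some $\varphi\in\mathcal E$, unique up to a constant.
- **(F5)** Let $g$ be quasi-continuous and bounded above, with a $\theta$-psh minorant. Its $\theta$-psh envelope $P(g)$ satisfies $P(g)\le g$ outside a pluripolar set, and $\mathrm{MA}(P(g))$ is carried by $\{P(g)=g\}$.
- **(F6)** There are $a,C>0$ such that $\int e^{-av}\omega^n\le C$ for every $\theta$-psh $v$ with $\sup_X v=0$.

Let $\mu=\mathrm{MA}(\varphi)$ with $\varphi\in\mathcal E$. Pluripolar sets are ignored in the set inclusions below. Put
$$D=\rho-\varphi,\qquad F(t)=\mu(D>t),\qquad V(t)=\mathrm{MA}(\rho)(D>t).$$
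Our test functions are envelopes of functions of $\varphi$, in the spirit of Guedj and Lu [GL].

**Lemma 2.1.** *Suppose $F(t)>0$ for all $t$. There is a locally finite union of intervals $\Gamma\subset[0,\infty)$, whose complement has finite length, such that $V(t)/F(t)\to0$ as $t\to\infty$ in $\Gamma$.*

*Proof.* Let $\tau_k=\min\{t\ge0:F(t)\le2^{-k}\}$, so that $\tau_k\to\infty$. Set
$$\Gamma=\bigcup_{k\ge1}[\tau_k+2k^{-2},\tau_{k+1}),$$
where some intervals may be empty. The complement has finite length, and $F>2^{-k-1}$ on the $k$-th interval.

Choose a continuous $g:[0,\infty)\to[0,k^2]$ which vanishes on $[0,\tau_k+k^{-2}]$ and equals $k^2$ on $[\tau_k+2k^{-2},\infty)$. Put
$$v=P(\rho-g(D)),\qquad w=\rho+k^{-4}(v-\rho)-\tau_k .$$
Since $\rho-k^2\le v\le\rho$, we have
$$\{D>\tau_k+k^{-2}\}\subset\{\varphi<w\}\subset\{D>\tau_k\}.$$
By (F5) and (F3),
$$\mathrm{MA}(v)(v<\rho)\le\mathrm{MA}(v)(\varphi<w)\le k^{4n}\mathrm{MA}(w)(\varphi<w)\le k^{4n}F(\tau_k).$$
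For large $k$ the right side is less than 1. Then $v=\rho>-\infty$ somewhere, so $\sup_X v=0$ by (F1). Also $v\le-k^2$ on $\{D>\tau_k+2k^{-2}\}$. Hence (F1) and (F6) give
$$V(\tau_k+2k^{-2})\le C'e^{-ak^2}=o(2^{-k}).\qquad∎$$

**Lemma 2.2.** *Let $\gamma$ be continuous with $0\le\gamma(\tau)\le\tau$, and let $u=P(\rho-\gamma(D))$. Then $u\in\mathcal E$. Suppose $t\ge0$ and $0<\varepsilon\le\frac12$ satisfy $|\gamma(\tau)-\gamma(t)|\le\varepsilon|\tau-t|$ for all $\tau\ge0$. Then*
$$\mathrm{MA}(u)(D>t)\le(1-2\varepsilon)^nV(t)+2n\varepsilon F(t).$$

*Proof.* We have $\varphi\le u\le\rho$, so $u\in\mathcal E$. Let
$$w=(1-2\varepsilon)\rho+2\varepsilon\varphi+2\varepsilon t-\gamma(t)\in\mathcal E+\mathbb R .$$
The difference $\rho-\gamma(D)-w=2\varepsilon(D-t)-(\gamma(D)-\gamma(t))$ has the sign of $D-t$. By (F5) and (F3),
$$\mathrm{MA}(u)(D>t)=\mathrm{MA}(u)(w<u)\le\mathrm{MA}(w)(w<u)\le\mathrm{MA}(w)(D>t).$$
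Expand $\mathrm{MA}(w)$ by multilinearity. The term $\mathrm{MA}(\rho)$ has coefficient $(1-2\varepsilon)^n$. The other coefficients sum to at most $2n\varepsilon$. By (F3), each of the corresponding normalized mixed measures gives mass at most $F(t)$ to $\{\varphi<\rho-t\}$. ∎

**The first implication.** Let $\mu$ be non-pluripolar and write $\mu=\mathrm{MA}(\varphi)$. Suppose $\varphi\notin\widetilde{\mathcal E}_\chi$. We show that $(I_\chi)$ fails. Since $F>0$ everywhere, Lemma 2.1 provides $\Gamma$.

Put $\varepsilon_j=2^{-j}$ and $b_0=0$. We choose numbers $b_{j-1}+1\le a_j<b_j$ inductively, and define
$$\gamma(t)=\int_0^t\sum_{j\ge1}\varepsilon_j\mathbf 1_{\Gamma\cap[a_j,b_j)}(\tau)\,d\tau .$$
First take $a_j$ so large that
$$\gamma(b_{j-1})\le\varepsilon_j(a_j-b_{j-1}),\qquad V\le\varepsilon_jF\ \text{ on }\Gamma\cap[a_j,\infty).$$
Then choose $b_j$ so that the Stieltjes integral satisfies
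$$\int_{a_j}^{b_j}F\,d(\chi\circ\gamma)=1.\tag{2}$$
This is possible because the integral is continuous in $b_j$ and diverges for $b_j=\infty$. Indeed, with $b_j=\infty$ we would have $\gamma(t)\ge\varepsilon_jt/2$ for large $t$, while $\int\chi(\varepsilon_jD/2)\,d\mu=\infty$.

Let $t\in[a_j,b_j)$. Then $|\gamma(\tau)-\gamma(t)|\le\varepsilon_j|\tau-t|$ for all $\tau\geq0$. For $\tau\ge b_{j-1}$ this follows from the bound on $\gamma'$. For $\tau<b_{j-1}$ it follows from
$$\gamma(t)\le\gamma(b_{j-1})+\varepsilon_j(t-a_j)\le\varepsilon_j(t-b_{j-1}).$$
By Lemma 2.2, the function $u=P(\rho-\gamma(D))\in\mathcal E$ satisfies
$$\mathrm{MA}(u)(D>t)\le(2n+1)\varepsilon_jF(t)\qquad\text{for }t\in\Gamma\cap[a_j,b_j).$$
The measure $d(\chi\circ\gamma)$ is carried by these sets, because their complement is a countable union of intervals on which $\gamma$ is constant. Hence (F5) and (2) give
$$\int\chi(\rho-u)\,\mathrm{MA}(u)=\int_0^\infty\mathrm{MA}(u)(D>t)\,d(\chi\circ\gamma)(t)\le(2n+1)\sum_j\varepsilon_j<\infty,$$
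$$\int\chi(\rho-u)\,d\mu\ge\int_0^\infty F\,d(\chi\circ\gamma)=\sum_j1=\infty .$$
So $(I_\chi)$ fails.

It remains to see that, in the Kähler case, $(I_\chi)$ forces $\mu$ to be non-pluripolar. A pluripolar set $Z$ lies in $\{v=-\infty\}$ for some $v\in\mathcal E$ [GZ, Example 5.2]. Choose $\gamma$ concave, increasing and unbounded, with $\gamma(0)=0$ and $\gamma'\le\frac12$, growing so slowly that $\chi(\gamma(-v))\in L^1(\mathrm{MA}(v))$. Then $u=-\gamma(-v)$ is $\omega$-psh. Lemma 2.2, applied to $v$ with $\varepsilon=\frac12$, gives $u\in\mathcal E_\chi$. As $u=-\infty$ on $Z$, we get $\mu(Z)=0$.

**The second implication.** Let $\mu=\mathrm{MA}(\varphi)$ and $\varphi,u\in\mathcal E_{\chi(\varepsilon\,\cdot)}$. By (F3),
$$\mu(\rho-u>2t)\le F(t)+\mu(u<\varphi-t)\le F(t)+\mathrm{MA}(u)(\rho-u>t).$$
Integrating against $d\chi(\varepsilon t)$ gives $\int\chi(\varepsilon(\rho-u)/2)\,d\mu<\infty$. This proves Theorem 1. ∎

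## 3. A lemma on the simple random walk

The counterexamples are toric. Their Monge–Ampère measures charge tori indexed by the histories of a random walk. The guiding idea is Gaveau's stochastic control interpretation of the equation [Ga]: the walk gains from the mass it meets and pays for moving. For small masses the net gain stays bounded. After the masses are multiplied by a large constant, it diverges. The proofs use only convexity and the lemma below.

A *word* $w$ is a finite sequence of signs $\pm1$. Let $|w|$ be its length, $S(w)$ its sum, and $w^-$ the word with the last letter removed. Write $w\prec w'$ if $w$ is a proper prefix of $w'$.

**Lemma 3.1.** *There is an absolute constant $C_0\ge2$ with the following property. For each $\eta\in(0,1)$ there are an integer $N\ge1/\eta$, smooth functions $H_w:\mathbb R\to\mathbb R$ for $|w|\le N$, and a set $G$ of words with $1\le|w|\le N$, such that:*

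*(a) $0\le H_w\le\eta N$ and $|H_w''|\le C_0$;*

*(b) $H_{w'}(S(w'))\ge H_w(S(w'))+1$ whenever $w\prec w'$ and $w'\in G$;*

*(c) $|S(w)|\le2\sqrt N$ for $w\in G$, and $\sum_{w\in G}2^{-|w|}\ge N/4$.*

The point is that $C_0$ does not depend on $\eta$.

*Proof.* Fix a smooth $\beta:\mathbb R\to[0,1]$ equal to 1 on $[-1,1]$ and supported in $[-2,2]$. Put $B=\sup|\beta''|$ and, for $j\ge0$,
$$k_j=2^{j+8},\qquad N_j=\prod_{i<j}k_i^8,\qquad h_j=\prod_{i<j}k_i^7,\qquad r_j=k_j\sqrt{N_j}.$$
We construct smooth functions $H^j_w$, $|w|\le N_j$, with
$$H^j_\emptyset=0,\qquad H^j_{w^-}\le H^j_w\le h_j\,\beta(\cdot/r_j),\qquad|(H^j_w)''|\le B+B\sum_{i<j}k_i^8\frac{h_i}{N_i}.\tag{3}$$
Call a nonempty word $w$ *marked at level $j$* if $H^j_w(S(w))\ge H^j_{w^-}(S(w))+1$. Let $e_jN_j$ be the expected number of marked prefixes of a uniformly random word of length $N_j$. We will have $e_0=1$ and $e_{j+1}\ge e_j-38/k_j$.

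For $j=0$ take $H^0_{\pm1}=\beta(\cdot/r_0)$.

*The inductive step.* Put $K=k_j^8$ and $M=k_j^7$. Write a nonempty word of length at most $N_{j+1}=KN_j$ uniquely as
$$w=w_1\cdots w_i\,v,\qquad 0\le i<K,\quad|w_l|=N_j,\quad1\le|v|\le N_j .$$
Set $Y_l=S(w_1\cdots w_l)$, $Y_0=0$, and
$$U_i(x)=\sum_{l=0}^i\beta\Big(\frac{x-Y_l}{r_j}\Big),\qquad U_{-1}=0 .$$
Call stage $i$ *active* if $U_i\le M\beta(\cdot/r_{j+1})$ on $\mathbb R$. This depends only on $w_1,\dots,w_i$, and it implies that all earlier stages are active. Define
$$H^{j+1}_w=\begin{cases}h_jU_{i-1}+H^j_v(\cdot-Y_i)&\text{if stage $i$ is active,}\\ H^{j+1}_{w^-}&\text{otherwise.}\end{cases}$$

In an active stage, (3) gives $H^{j+1}_w\le h_jU_i\le h_{j+1}\beta(\cdot/r_{j+1})$. Moreover
$$H^{j+1}_w-H^{j+1}_{w^-}\ge(H^j_v-H^j_{v^-})(\cdot-Y_i)\ge0 .$$
The first inequality is an equality if $|v|>1$. If $|v|=1$, it follows from $H^{j+1}_{w^-}\le h_jU_{i-1}$. The bound on second derivatives increases by at most $BKh_j/r_j^2\le Bk_j^8h_j/N_j$. So (3) holds at level $j+1$.

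In an active stage, $w$ is marked whenever $v$ is. Since $v$ is independent of $w_1,\dots,w_i$,
$$e_{j+1}\ge e_j\cdot\mathbb P(\text{stage }K-1\text{ is active}).$$

*The probability of being active.* Since $r_{j+1}\ge4r_j$, stage $K-1$ is active provided that
$$\max_l|Y_l|\le r_{j+1}/2\qquad\text{and}\qquad\sup U_{K-1}\le M .$$
By Kolmogorov's maximal inequality, the first condition fails with probability at most $4N_{j+1}/r_{j+1}^2=k_j^{-2}$.

For the second condition, note that
$$(\sup U_{K-1})^2\le\#\{(i,l):0\le i,l<K,\ |Y_i-Y_l|\le4r_j\}.$$
A sum of $k$ independent signs takes any given value with probability at most $k^{-1/2}$. So for $i\ne l$,
$$\mathbb P(|Y_i-Y_l|\le4r_j)\le\frac{9r_j}{\sqrt{|i-l|N_j}}=\frac{9k_j}{\sqrt{|i-l|}} .$$
Hence $\mathbb E(\sup U_{K-1})^2\le K+36k_jK^{3/2}\le37k_j^{13}$. By Markov's inequality, the second condition fails with probability at most $37/k_j$.

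Thus $e_{j+1}\ge e_j-38/k_j$. Consequently $e_j\ge1-38/128>\frac12$ for all $j$.

*Conclusion.* We have $h_j/N_j=\prod_{i<j}k_i^{-1}$, so $\sum_jk_j^8h_j/N_j$ converges. By (3) this gives $C_0$. Choose $j$ with $h_j/N_j\le\eta$, and put $N=N_j$, $H_w=H^j_w$. Let $G$ consist of the marked words with $|S(w)|\le2\sqrt N$. Then (a) and (b) follow from (3). By Chebyshev's inequality, the expected number of prefixes with $|S|>2\sqrt N$ is at most $N/4$. This gives (c). ∎

## 4. A configuration of points and slopes

Let $n\ge3$ and $m=n-1$. Write points of $\mathbb R^n$ as $y=(y',x)$ with $y'=(y_1,\dots,y_m)$. For a convex function $\Phi$, let $\partial\Phi(y)$ be its set of subgradients at $y$. Write $|E|$ for the Lebesgue measure of a set $E$. Put
$$q(x)=\frac x2+\frac{x^2}{32}.$$

**Proposition 4.1.** *There exist a constant $c\in(0,1)$, points $o_0=0,o_1,o_2,\dots$ in $\mathbb R^n$, and disjoint finite nonempty index sets $I_1,I_2,\dots$ with the following data and properties. Each $\alpha\in I=\bigcup_b I_b$ carries a point $y_\alpha=(-T_\alpha,x_\alpha)$, a number $a_\alpha$, and a compact box $Q_\alpha\subset\mathbb R^n$ of positive volume. For $p\in Q_\alpha$ put*
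$$\ell_{\alpha,p}(y)=a_\alpha+p\cdot(y-y_\alpha).$$

**(P1)** *For $\alpha\in I_b$, $p\in Q_\alpha$ and $i\le m$,*
$$|x_\alpha|\le2,\qquad T_{\alpha,i}\ge2^{b+4},\qquad a_\alpha\ge q(x_\alpha)\ge-1,$$
$$p_i>0,\qquad p_1+\dots+p_m\le2^{-b-3},\qquad\tfrac14\le p_n\le\tfrac34 .$$

**(P2)** *For $\alpha\in I_b$, $p\in Q_\alpha$ and $x\in\mathbb R$, we have $\ell_{\alpha,p}(0,x)\le q(x)+2^{1-b}$. In particular $\ell_{\alpha,p}(y)\le1+p\cdot y$.*

**(P3)** *$\ell_{\alpha,p}(y_{\alpha'})\le a_{\alpha'}$ for all $\alpha,\alpha'\in I$ and $p\in Q_\alpha$.*

**(P4)** *Let $\Phi:\mathbb R^n\to\mathbb R$ be convex, nondecreasing in $y_1,\dots,y_m$, and $L$-Lipschitz in $x$. Then $\Phi(y_\alpha)\le\Phi(o_{b-1})+2L$ for $\alpha\in I_b$. If moreover $|\partial\Phi(y_\alpha)|\ge A|Q_\alpha|$ for all $\alpha\in I_b$, then*
$$\Phi(o_b)\le\Phi(o_{b-1})+2L-\tfrac c8A^{1/n}.$$

*Proof.* Put $\kappa=1/(32C_0)$, and fix $c>0$ with $16c^2+2mc\le\kappa$.

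**Construction of block $b$.** Apply Lemma 3.1 with $\eta=2^{-b}$, obtaining $N$, $H_w$ and $G$. Put $\delta=N^{-1/2}$, so that $\delta^2\le2^{-b}$. Put $\Lambda_b=1/(c\delta^2)\ge2$.

Order the words of length at most $N+1$ lexicographically in two ways: once with $+1$ before $-1$, and once with $-1$ before $+1$. In both orders a word precedes its extensions. Let $\nu_1(w)$ and $\nu_2(w)$ be the ranks of $w$, and put $\nu_i=\nu_2$ for $2<i\le m$. Then
$$w\prec w'\iff\nu_i(w)<\nu_i(w')\text{ for all }i\le m .$$
This is the classical realization of a tree as the intersection of two linear orders. It is the step that requires $m\ge2$.

For $\alpha=(b,w)$ with $|w|\le N+1$, put
$$T_{\alpha,i}=R_b\Lambda_b^{-\nu_i(w)},\qquad x_\alpha=\delta S(w),\qquad y_\alpha=(-T_\alpha,x_\alpha).$$
Choose $R_b$ so large that every $T_{\alpha,i}$ is at least $m2^{b+3}$, and at least $\Lambda_{b'}T_{\alpha',i}$ for every $\alpha'$ in an earlier block $b'$. Put $o_b=y_{(b,\emptyset)}$ and $I_b=\{b\}\times G$.

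For $\alpha=(b,w)\in I_b$ define
$$q_\alpha(x)=q(x)+2^{-b}+\kappa\delta^2H_w(x/\delta),\qquad a_\alpha=q_\alpha(x_\alpha),$$
$$Q_\alpha=\prod_{i=1}^m\Big[\frac{c\delta^2}{T_{\alpha,i}},\frac{2c\delta^2}{T_{\alpha,i}}\Big]\times\big[q_\alpha'(x_\alpha)-c\delta,\ q'_\alpha(x_\alpha)+c\delta\big].$$

**(P1).** Since $H_w\ge0$ and $H_w''\le C_0$, we have $(H_w')^2\le2C_0H_w\le2C_0N$. Hence $|q_\alpha'-q'|\le\kappa\sqrt{2C_0}\le\frac1{32}$. Also $q'\in[\frac38,\frac58]$ on $[-2,2]$, and $c\delta\le\frac1{32}$. This gives the bound on $p_n$. The other assertions are immediate.

**(P2).** We have $q_\alpha''\ge\frac1{16}-\kappa C_0=\frac1{32}$. Therefore
$$\ell_{\alpha,p}(0,x)\le q_\alpha(x)-\frac{(x-x_\alpha)^2}{64}+c\delta|x-x_\alpha|+2mc\delta^2\le q_\alpha(x)+\kappa\delta^2.\tag{4}$$
The right side is at most $q(x)+(1+2\kappa)2^{-b}$.

**(P3).** Let $\alpha=(b,w)$ and $\alpha'=(b',w')\ne\alpha$. We have
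$$\ell_{\alpha,p}(y_{\alpha'})=\ell_{\alpha,p}(0,x_{\alpha'})-\sum_{i\le m}p_iT_{\alpha',i},$$
and every term of the sum is positive. There are three cases.

- If $b'<b$, then (P2) gives $\ell_{\alpha,p}(y_{\alpha'})\le q(x_{\alpha'})+2^{-b'}\le a_{\alpha'}$.
- If $b'=b$ and $w\prec w'$, then (4) and Lemma 3.1(b) give $\ell_{\alpha,p}(y_{\alpha'})\le q_\alpha(x_{\alpha'})+\kappa\delta^2\le a_{\alpha'}$.
- Otherwise $T_{\alpha',i}\ge\Lambda_bT_{\alpha,i}$ for some $i$, so $p_iT_{\alpha',i}\ge1$. Then (P2) gives $\ell_{\alpha,p}(y_{\alpha'})\le q(x_{\alpha'})\le a_{\alpha'}$.

**(P4).** Fix $b$ and index the points of the block by words. The monotonicity and the Lipschitz bound give
$$\Phi(y_w)\le\Phi(o_{b-1})+L|x_w|\qquad(|w|\le N+1).\tag{5}$$
This proves the first assertion.

For $|w|\le N$, let $w+$ and $w-$ be its two one-letter extensions, and put
$$d_w^\pm=\Phi(y_{w\pm})-\Phi(y_w),\qquad d_w=\tfrac12(d_w^++d_w^-).$$
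Let $p\in\partial\Phi(y_w)$. Then $p_1,\dots,p_m\ge0$. Since $T_{w\pm,i}\le T_{w,i}/2$,
$$d^\pm_w\ge\tfrac12\sum_{i\le m}p_iT_{w,i}\pm\delta p_n .$$
It follows that $d_w\ge0$, that $0\le p_i\le2d_w/T_{w,i}$ for $i\le m$, and that $-d_w^-\le\delta p_n\le d_w^+$. This yields the Alexandrov-type bound
$$|\partial\Phi(y_w)|\le\frac{(2d_w)^n}{\delta\prod_iT_{w,i}} .$$
For $w\in G$ we have $|Q_w|=2(c\delta^2)^n/(\delta\prod_iT_{w,i})$. So the hypothesis gives $d_w\ge\frac12c\delta^2A^{1/n}$ for $w\in G$. Summing over the tree and using Lemma 3.1(c),
$$2^{-N-1}\sum_{|w|=N+1}\Phi(y_w)-\Phi(o_b)=\sum_{|w|\le N}2^{-|w|}d_w\ge\frac c8A^{1/n}.$$
The mean of $|x_w|$ over the words of length $N+1$ is at most $\delta\sqrt{N+1}\le2$. Now (5) finishes the proof. ∎

## 5. Proofs of Theorems 2 and 3

### 5.1. Reduction to projective space

Let $X$ be projective and let $\omega$ have rational class. Embed $X$ by a multiple of this class and project generically. This gives a finite surjective morphism $\pi:X\to\mathbb P^n$ with $\pi^*\omega_{FS}=\tau\omega+dd^cg$, where $\tau>0$ and $g\le0$ is smooth.

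For $u\in\mathcal E(\mathbb P^n,\omega_{FS})$, the function $u^X=(u\circ\pi+g)/\tau$ is $\omega$-psh. Outside an analytic set $\pi$ is a covering, and non-pluripolar products do not charge analytic sets. Hence
$$\mathrm{MA}(u^X)=(\deg\pi)^{-1}\pi^*\mathrm{MA}(u),$$
and $u^X\in\mathcal E$. The function $u^X$ is continuous if $u$ is. It is bounded, lies in $\widetilde{\mathcal E}_\chi$, or lies in $\bigcap_\lambda\mathcal E_{\chi(\lambda\,\cdot)}$ exactly when $u$ does. A smooth positive density $f$ pulls back to the smooth positive density $f\circ\pi$.

By uniqueness in (F4), it suffices to prove Theorems 2(a) and 3 on $(\mathbb P^n,\omega_{FS})$.

### 5.2. Toric potentials

Let $\mathrm{Log}(z)=(\log|z_1|,\dots,\log|z_n|)$ on $(\mathbb C^*)^n$. We use two toric models, with $\Delta_k$ the standard simplex in $\mathbb R^k$:

- $(\mathbb P^n,\omega_{FS})$, with moment polytope $\Delta=\Delta_n$;
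- $\mathbb P^m\times\mathbb P^1$ with $\omega_\lambda=\lambda^{1/m}\omega_{FS}\oplus\lambda^{-1}\omega_{FS}$, whose polytope $\Delta=\lambda^{1/m}\Delta_m\times[0,1/\lambda]$ has volume independent of $\lambda$.

In each case $\omega=dd^c(\Phi_0\circ\mathrm{Log})$ for the standard convex potential $\Phi_0$. On $\mathbb P^n$ it is $\frac12\log(1+\sum e^{2y_i})$. Let $h(y)=\max_{p\in\Delta}p\cdot y$. Then $0\le h\le\Phi_0\le h+C_1$, and $(h-\Phi_0)\circ\mathrm{Log}$ extends continuously to $X$.

We use the standard dictionary [CGSZ]. The torus-invariant $\omega$-psh functions are the extensions of the functions $\varphi=(\Phi-\Phi_0)\circ\mathrm{Log}$, where $\Phi$ is convex and $\Phi\le h+O(1)$. The latter condition is equivalent to $\partial\Phi\subset\Delta$. The measure $\mathrm{MA}(\varphi)$ is invariant and carried by $(\mathbb C^*)^n$, and for Borel sets $E\subset\mathbb R^n$,
$$\mathrm{MA}(\varphi)(\mathrm{Log}^{-1}E)=|\partial\Phi(E)|/|\Delta|.\tag{6}$$
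By uniqueness, the potential of an invariant non-pluripolar probability measure is invariant.

**The density.** On $\mathbb P^n$ let $Y$ be the line which is the closure of $\{z_1=\dots=z_m=0\}$. Put $A=(24/c)^n$. Given an invariant $\psi\in\mathcal E$, we have $\mathrm{MA}(\psi)(Y)=0$. So there is a smooth invariant cutoff $0\le\zeta\le1$, equal to 1 near $Y$, with $A\int\zeta\,\mathrm{MA}(\psi)<1$. Put
$$f=A\zeta+1-A\int\zeta\,\mathrm{MA}(\psi).\tag{7}$$
Then $f$ is smooth, positive and invariant, $f\ge A$ near $Y$, and $f\,\mathrm{MA}(\psi)$ is a probability measure. With this $A$ and $L=1$, the conclusion of (P4) reads
$$\Phi(o_b)\le\Phi(o_{b-1})-1.\tag{8}$$

### 5.3. Proof of Theorem 2

We construct $\psi$ on $\mathbb P^n$ and on $(\mathbb P^m\times\mathbb P^1,\omega_1)$ simultaneously. Let $\tilde q$ be the supremum of the affine minorants of $q$ with slope in $[\frac14,\frac34]$. Define
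$$\Psi(y)=\max\Big\{h(y)-3,\ \tilde q(x),\ \sup_{\alpha\in I,\,p\in Q_\alpha}\ell_{\alpha,p}(y)\Big\}.$$
This function is convex and at most $h+1$. Let $\psi$ be the corresponding $\omega$-psh function.

**The masses.** We have $h(y_\alpha)-3\le-1\le a_\alpha$ and $\tilde q(x_\alpha)\le a_\alpha$. With (P3) this gives $\Psi(y_\alpha)=a_\alpha$. Therefore
$$Q_\alpha\subset\partial\Psi(y_\alpha)\qquad\text{for all }\alpha\in I.\tag{9}$$

**Continuity of $\psi$.** Put $R=\max(0,y_1,\dots,y_m)$. In both models, (P1) and (P2) show that $\tilde q$ and all the $\ell_{\alpha,p}$ are at most
$$1+\frac R{16}+\max\Big(\frac x4,\frac{3x}4\Big)\le\min\Big(h+1-\frac R8,\ \ h+1+\frac R{16}-\frac{|x|}4\Big).$$
Hence $\Psi=h-3$ outside $\{R\le32,\ |x|\le32\}$. So $\psi$ is continuous outside a compact subset of $\mathbb C^m\times\mathbb C^*$.

Let $\Psi_B$ be defined like $\Psi$, using only the blocks $b\le B$. Then $\Psi_B\circ\mathrm{Log}$ extends continuously to $\mathbb C^m\times\mathbb C^*$. Indeed, it involves finitely many compact boxes, on which $p_1,\dots,p_m$ are bounded away from 0. For $\alpha\in I_b$ and $R\le32$, (P1) and (P2) give
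$$\ell_{\alpha,p}(y)\le\tilde q(x)+2^{1-b}+32\cdot2^{-b-3}=\tilde q(x)+6\cdot2^{-b}.$$
Thus $0\le\Psi-\Psi_B\le6\cdot2^{-B}$ everywhere. It follows that $\psi$ is continuous on $X$.

**Proof of (a).** On $\mathbb P^n$, take $f$ as in (7). Let $\varphi\in\mathcal E$ solve $\mathrm{MA}(\varphi)=f\,\mathrm{MA}(\psi)$, and let $\Phi$ be its convex function. Since $\partial\Phi\subset\Delta_n$, the function $\Phi$ is nondecreasing in each variable and 1-Lipschitz in $x$.

For large $b$ and $\alpha\in I_b$, the torus $\mathrm{Log}^{-1}(y_\alpha)$ lies in $\{f\ge A\}$, by (P1). Then (6) and (9) give $|\partial\Phi(y_\alpha)|\ge A|Q_\alpha|$. So (8) holds for all large $b$, and $\Phi(o_b)\to-\infty$. As $\Phi_0\ge0$, the function $\varphi$ is unbounded. A bounded solution would have full mass, so it would differ from $\varphi$ by a constant. Hence there is none.

**Proof of (b).** On $\mathbb P^m\times\mathbb P^1$, let $\mu=\mathrm{MA}(\psi)$ with respect to $\omega_1$. Fix $\lambda>16/c$, and let $\Phi$ correspond to the potential of $\mu$ with respect to $\omega_\lambda$. It is nondecreasing in each variable and $(1/\lambda)$-Lipschitz in $x$. The two polytopes have equal volume, so (6) and (9) give $|\partial\Phi(y_\alpha)|\ge|Q_\alpha|$. By (P4),
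$$\Phi(o_b)\le\Phi(0)-b\Big(\frac c8-\frac2\lambda\Big)\longrightarrow-\infty .$$
So this potential is unbounded. ∎

### 5.4. Proof of Theorem 3

We work on $\mathbb P^n$ and combine rescaled finite pieces of the configuration. For $j\ge1$ put $J_j=I_1\cup\dots\cup I_{j^2+3}$, and fix $\alpha_j\in I_{j^2+3}$.

**Parameters.** Put $s_0=0$. We choose $s_j$ inductively and define $\sigma_j>0$ by
$$\sigma_j^m=\frac{2^{-j}}{\chi(js_j)}.\tag{10}$$
We require:

- (i) $s_j\ge\max(1,5s_{j-1})$ and $\sigma_j<1$;
- (ii) if $j\ge2$, then $\sigma_j\le\sigma_{j-1}p_1$ for all $\alpha\in J_{j-1}$ and $p\in Q_\alpha$;
- (iii) $|Q_{\alpha_j}|\,\chi(2js_j)\ge2^j\chi(js_j)$.

Conditions (i) and (ii) hold for all large $s_j$. Condition (iii) holds for arbitrarily large $s_j$, because $\chi$ is not doubling. By (ii), the sequence $\sigma_j$ decreases.

**The function $\Psi$.** For $\alpha\in J_j$ and $p=(p',p_n)\in Q_\alpha$, put
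$$y^j_\alpha=\Big(-\frac{s_j}{\sigma_j}T_\alpha,\ s_jx_\alpha\Big),\qquad\ell^j_{\alpha,p}(y',x)=s_j\,\ell_{\alpha,p}\Big(\frac{\sigma_jy'}{s_j},\frac x{s_j}\Big)-2s_j .$$
By (P2),
$$\ell^j_{\alpha,p}(y)\le-s_j+\sigma_j\,p'\cdot y'+p_nx.\tag{11}$$
Put also
$$g_j(y)=(1-\sigma_j)h(y)+\sigma_j\max_{i\le m}y_i-5s_{j-1}.$$
Let $\Psi$ be the supremum of all the $g_j$ and all the $\ell^j_{\alpha,p}$. It is convex and $\Psi\le h$. Let $\psi\le0$ be the corresponding $\omega_{FS}$-psh function.

**The masses.** Fix $k\geq1$ and $\alpha'\in J_k$. We claim that $\Psi(y^k_{\alpha'})=s_k(a_{\alpha'}-2)$. This number is at least $-3s_k$. At the point $y^k_{\alpha'}$ we have $|x|\le2s_k$, $h\le2s_k$, and $y_i\le-32s_k/\sigma_k$ for $i\le m$. So at this point:

- $g_j\le2s_k-32s_k$ for $j\le k$;
- $g_j\le2s_k-5s_k$ for $j>k$;
- $\ell^j_{\alpha,p}\le2s_k-32s_k$ for $j<k$, by (11) and (ii);
- $\ell^j_{\alpha,p}\le2s_k-5s_k$ for $j>k$, by (11) and (i);
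- $\ell^k_{\alpha,p}\le s_k(a_{\alpha'}-2)$ by (P3), with equality when $\alpha=\alpha'$.

This proves the claim. Hence every $\ell^k_{\alpha',p}$ supports $\Psi$ at $y^k_{\alpha'}$, and
$$|\partial\Psi(y^k_{\alpha'})|\ge\sigma_k^m|Q_{\alpha'}|.\tag{12}$$

**The energy of $\psi$.** Let $\Psi^*$ be the Legendre transform of $\Psi$. It is nonnegative because $\Psi(0)\le0$.

Let $p\in\Delta_n$ satisfy $p_1+\dots+p_m\ge\sigma_j$. Then $p$ lies in $(1-\sigma_j)\Delta_n+\sigma_j\,\mathrm{conv}(e_1,\dots,e_m)$, where the $e_i$ are the coordinate vectors. So $p\cdot y\le g_j(y)+5s_{j-1}$ for all $y$, which gives
$$\Psi^*(p)\le5s_{j-1}.\tag{13}$$
Since $\sigma_j\to0$, the function $\Psi^*$ is finite on the interior of $\Delta_n$. Every interior point is therefore a subgradient of $\Psi$. By (6), $\psi\in\mathcal E$.

Suppose that $h(y)-\Psi(y)>10s_{j-1}$ and $p\in\partial\Psi(y)$. Choose $v\in\Delta_n$ with $v\cdot y=h(y)$. Then
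$$\Psi^*\Big(\frac{p+v}2\Big)\ge\frac{\Psi^*(p)}2+\frac{h(y)-\Psi(y)}2>5s_{j-1}.$$
By (13), $p_1+\dots+p_m<2\sigma_j$. So by (6), the preimage of $\{h-\Psi>10s_{j-1}\}$ has $\mathrm{MA}(\psi)$-mass at most $n!\,2^m\sigma_j^m$. By (10), for every $\lambda>0$,
$$\int\chi(-\lambda\psi)\,\mathrm{MA}(\psi)\le\chi(\lambda C_1)+n!\,2^m\sum_{j\ge1}2^{-j}\,\frac{\chi(\lambda(10s_j+C_1))}{\chi(js_j)}<\infty .$$

**The energy of the new potential.** Take $f$ as in (7). Let $\varphi\in\mathcal E$ solve $\mathrm{MA}(\varphi)=f\,\mathrm{MA}(\psi)$, with convex function $\Phi$. For large $j$, all the tori $\mathrm{Log}^{-1}(y^j_\alpha)$, $\alpha\in J_j$, lie in $\{f\ge A\}$. The function
$$\Phi_j(y',x)=s_j^{-1}\Phi(s_jy'/\sigma_j,\ s_jx)$$
is convex, nondecreasing in each variable, and 1-Lipschitz in $x$. By (6) and (12),
$$|\partial\Phi_j(y_\alpha)|=\sigma_j^{-m}|\partial\Phi(y^j_\alpha)|\ge A|Q_\alpha|\qquad(\alpha\in J_j).$$
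Apply (8) to $\Phi_j$ for $b=1,\dots,j^2+2$, and then the first assertion of (P4) to $\alpha_j$. We get $\Phi_j(y_{\alpha_j})\le\Phi_j(0)-j^2$. Hence
$$\varphi\le\Phi(0)-j^2s_j\qquad\text{on the torus }\mathrm{Log}^{-1}(y^j_{\alpha_j}).$$
This torus has $\mathrm{MA}(\varphi)$-mass at least $\sigma_j^m|Q_{\alpha_j}|$.

Fix $\varepsilon>0$. For large $j$ we have $-\varepsilon\varphi\ge2js_j$ on this torus. By (10) and (iii), the torus contributes at least
$$\chi(2js_j)\,\sigma_j^m\,|Q_{\alpha_j}|\ge1$$
to $\int\chi(-\varepsilon\varphi)\,\mathrm{MA}(\varphi)$. The points $y^j_{\alpha_j}$ tend to infinity, so infinitely many of these tori are distinct. The integral therefore diverges for every $\varepsilon>0$, and $\varphi\notin\widetilde{\mathcal E}_\chi$. By uniqueness, $f\,\mathrm{MA}(\psi)\notin\mathrm{MA}(\widetilde{\mathcal E}_\chi)$. ∎
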